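# Root numbers of hyperelliptic curves over local fields of odd residue characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dokchitser, Dokchitser, Maistret and Morgan used cluster pictures to determine the inertia representation of any hyperelliptic curve over a local field of odd residue characteristic, and its root number when the curve is semistable. We give a closed formula for the root number of every such curve, in any genus and with arbitrary wild ramification. We deduce Morgan's generalised Kramer–Tunnell conjecture in odd residue characteristic. Consequently, the 2-parity conjecture holds for every hyperelliptic Jacobian over a number field after any quadratic extension in which the primes above 2 split.

## 1. Introduction

Let $K$ be a local field with residue field $k$ of order $q$ and odd characteristic $p$. Let $G\supset I\supset P$ be its absolute Galois, inertia and wild inertia groups. Let
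$$C:\ y^2=f(x)=c\prod_{r\in R}(x-r)$$
with $f$ separable of degree $n\ge 3$. Write $g$ for the genus, $J$ for the Jacobian and $w(J/K)=\pm1$ for the local root number.

### Previous results

The Galois representation theorem of [DDMM, Thm. 10.1] gives a cluster formula for the action of inertia on $H^1(C)$, for every $C$. The root number also depends on Frobenius, and [DDMM] computes it for semistable $C$. To my knowledge, formulas beyond that case were known only for:

* genus one, by Rohrlich [Ro] and Kobayashi [Ko];
* tame reduction and potentially totally toric reduction, by Bisatt [Bi1] (see [B+, §13]);
* irreducible $f$ of degree $p$ with maximal inertia image, by Bisatt [Bi2] and, for $p=5$, Melninkas [Me];
* special families with complex multiplication, such as $y^2=x^p+a$ [St].

Morgan [Mo, Conj. 1.7] conjectured a generalisation of the Kramer–Tunnell formula for the root number of $J$ over a quadratic extension. For odd $p$ he proved it when the extension is unramified or $J$ is semistable.

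### New results

For a finite separable extension $E/K$, write $v_E$ for the normalised valuation, $k_E$ for the residue field, $\chi_E$ for the quadratic character of $k_E^\times$, and $(\ ,\ )_E$ for the Hilbert symbol.

Choose uniformisers $\pi_r$ of the fields $K(r)$, $r\in R$, with $\pi_{\sigma r}=\sigma\pi_r$ for $\sigma\in G$. For a root $r$, let $L=K(r)$, let $e$ be the ramification index of $L/K$, and put
$$\delta_r=\prod_{r'\in Ir,\ r'\ne r}\Big(1-\frac{\pi_{r'}}{\pi_r}\Big)\in L,\qquad s=v_L(\delta_r).$$
Thus $s+e-1$ is the exponent of the different of $L/K$. Define
$$\kappa_r=\begin{cases}\chi_L\big((-1)^{s/2}\,2^{e-1}\,\delta_r\pi_r^{-s}\big)&s\text{ even},\\[2pt]-\chi_L\big((-1)^{(s-1)/2}\,2^{e}\big)&s\text{ odd}.\end{cases}$$
Let $\Omega$ be the set of ordered pairs of distinct roots lying in the same $I$-orbit. Let $t$ be the split toric rank, and $u$ the unipotent rank, of the special fibre of the Néron model of $J$.

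**Theorem A.** *For every such curve,*
$$w(J/K)=(-1)^{t}\,\chi_K(-1)^{u}\prod_{r\in R/G}\kappa_r\prod_{(r,r')\in\Omega/G}\Big(f'(r)(r'-r),\ 1-\frac{\pi_{r'}}{\pi_r}\Big)_{K(r,r')}.$$

For $g\geq2$, both $t$ and $u$ are read off from the cluster picture [DDMM, Thms. 9.3, 10.1]. In the terminology of that paper, for $H=G$ or $I$, count the $H$-orbits of even non-übereven clusters $\mathfrak s\ne R$ such that $\epsilon_{\mathfrak s}$ is trivial on $\mathrm{Stab}_H(\mathfrak s)$. Subtract 1 if $R$ is übereven and $H$ fixes $\sqrt c$, and call the result $t_H$. Then $t=t_G$, and $2u+t_I$ is the tame conductor exponent.

**Example.** Take $y^2=x^p-pb$ over $\mathbb Q_p$, with $b$ a unit. With $\pi_r=r$ we have $\delta_r=p$, $s=p$, $t=0$ and $u=g$. The Hilbert symbols multiply to $(b/p)$, so $w=-(2b/p)$, in agreement with [Bi2]. Replacing $b$ by $\lambda^pb$, for a unit $\lambda$, preserves the cluster picture with its Galois action and the leading coefficient, but can change $w$. So some data beyond these is unavoidable.

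Put $\operatorname{def}(X)=1$ if a curve $X$ has no rational divisor of degree $g(X)-1$, and $\operatorname{def}(X)=0$ otherwise.

**Theorem B** (Morgan's conjecture for odd $p$). *Let $g\ge2$. Let $K'/K$ be a quadratic extension, $C'$ the corresponding twist of $C$, and $\Delta$ the discriminant of $f$. Then*
$$w(J/K')=(\Delta,K'/K)\,(-1)^{\operatorname{def}(C)+\operatorname{def}(C')+\dim_{\mathbb F_2}J(K)/N_{K'/K}J(K')}.$$

**Corollary C.** *Let $F'/F$ be a quadratic extension of number fields, and $J$ the Jacobian of a hyperelliptic curve of genus at least 2 over $F$. Suppose that each prime $\mathfrak p\mid 2$ of $F$ satisfies one of the following:*

1. *it splits in $F'$;*
2. *it is inert and $J$ has good reduction there;*
3. *$J$ has good ordinary reduction there and $[F_{\mathfrak p}(J[2]):F_{\mathfrak p}]$ is odd.*

*Then $w(J/F')=(-1)^{\operatorname{rk}_2(J/F')}$, where $\operatorname{rk}_2$ is the $2^\infty$-Selmer rank.*

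This removes the semistability hypothesis at odd primes from [Mo, Thm. 1.1]. We prove nothing new in residue characteristic 2.

### Method and credit

Modulo 2, $H^1(C)$ is essentially the permutation module on $R$. A sign is invisible modulo 2 but visible modulo 4. We therefore view $H^1(C)$ modulo 4 as a first-order deformation of the permutation module and compute the resulting change in the $\varepsilon$-factor.

Congruences for $\varepsilon$-factors go back to Deligne [De1] and Yasuda [Ya]. Proposition 2.1 is a form of the classical $x-T$ descent map [Sch]. Section 4.1 follows ideas of Deligne and Henniart [DH]. Proposition 4.3 is modelled on Kato's refined Swan conductor [Ka] and uses explicit reciprocity as in [Ko]. Lemma 4.4 is close to Saito's computation in [Sai].

## 2. The cohomology modulo 4

**Conventions.** Put $V=H^1(C_{\bar K},\mathbb Q_2)$ and fix $\bar{\mathbb Q}_2\cong\mathbb C$. We use Deligne's $\varepsilon$-factors, with uniformisers corresponding to geometric Frobenius, and their standard properties [Ta, §§3–4]. Write $w=\varepsilon/|\varepsilon|$, so that $w(J/K)=w(V)$.

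Let $\rho$ be the permutation representation on $R$. Decompose $V=V^P\oplus V^{\rm w}$ and $\rho=\rho^P\oplus\rho^{\rm w}$. Both summands of $V$ are symplectic up to the cyclotomic character, so their root numbers are $\pm1$ and independent of the additive character.

Besides $L,e,s$, we attach the following to a root $r$:

* $e=md$, where $d=2h+1$ is a power of $p$ and $p\nmid m$;
* $\nu=[k_L:k]$;
* the orbit $Y=Pr$, of size $d$, whose field of definition $L_0$ is the maximal tame subextension of $L/K$.

The map $r'\mapsto\pi_{r'}/\pi_r \bmod \mathfrak m$ identifies the $P$-orbits in $Ir$ with $\mu_m$. Hence, up to a principal unit,
$$\delta_r=m\prod_{r'\in Y,\ r'\neq r}(1-\pi_{r'}/\pi_r).\tag{1}$$
The discriminant of $L/L_0$ has valuation $s+d-1$. So, with $D_Y=\prod_{r'\ne r''\in Y}(r'-r'')$,
$$v_{L_0}(D_Y)=\sum_{r'\in Y,\ r'\ne r}v_L(r'-r)\equiv s\pmod 2.\tag{2}$$
The Swan conductor of $\rho$ is $\mathrm{sw}=\sum_{R/G}\nu s$.

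Write $\Omega=\Omega_{\rm t}\sqcup\Omega_{\rm w}$, where $\Omega_{\rm w}$ consists of the pairs in a single $P$-orbit. Let $\mathcal H_{\rm t}$ and $\mathcal H_{\rm w}$ be the corresponding parts of the product of Hilbert symbols in Theorem A.

Let $\Gamma=(K^{\rm sep})^\times/(1+\mathfrak m)$, written additively, with classes $[x]$. The group $P$ acts trivially on $\Gamma$. Multiplication by 2 on $\Gamma$ is surjective with kernel of order 2. For a free $\mathbb Z_2$-module $\Lambda$ with a finite Galois action, we get Kummer maps
$$\partial:(\Gamma\otimes\Lambda)^{G_E}\to H^1(E,\Lambda/2).$$

Let $\mathbf e_{r'r}$ be the matrix unit sending $r$ to $r'$, and put
$$\Xi=\sum_r[f'(r)]\otimes\mathbf e_{rr}+\sum_{r\ne r'}[r'-r]\otimes\mathbf e_{r'r}\ \in\ (\Gamma\otimes\operatorname{End}\mathbb Z_2[R])^G.$$
Halving the entries $P$-invariantly gives a cocycle $\xi:G\to\operatorname{End}\mathbb F_2[R]$ representing $\partial\Xi$. It vanishes on $P$, so its values commute with $P$. Let $\eta_c$ be the character of $\sqrt c$.

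**Proposition 2.1.** *There is a free $\mathbb Z_2$-module $M$ with a continuous $G$-action such that:*

1. *up to semisimplification, $M\otimes\mathbb Q_2$ is $V\oplus\eta_c$ for odd $n$ and $V\oplus\eta_c\oplus\eta_c(-1)$ for even $n$;*
2. *$M/4\cong(\mathbb Z/4)[R]$, with $\sigma$ acting as $(1+2\xi(\sigma))\rho(\sigma)$.*

*Proof.* Choose a square $x_0\in K$ of very negative valuation. Then $x_0-r$ is a square in $K(r)$, and $f(x_0)\in cK^{\times2}$. Let $\mathcal L$ be the rank one $\mathbb Z_2$-sheaf on $U=\mathbb A^1\setminus R$ attached to $\sqrt f$. Let $\mathcal F\subset\mathcal L$ be the subsheaf of sections vanishing at $x_0$.

Since $U$ is affine and connected, each $\mathcal F/2^j$ has geometric cohomology only in degree 1. So $M=H^1(U_{\bar K},\mathcal F)$ is free, and $M/2^j=H^1(U_{\bar K},\mathcal F/2^j)$. Residues identify $M/2=H^1(U_{\bar K},\mathbb F_2)$ with $\mathbb F_2[R]$.

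The module $M$ is an extension of $H^1(U_{\bar K},\mathcal L)$ by $\mathcal L_{x_0}=\eta_c$. Rationally, $H^1(U_{\bar K},\mathcal L)$ contains $V$. The quotient comes from the points at infinity, and is $\eta_c(-1)$ for even $n$ and $0$ for odd $n$. This proves the first assertion.

In a basis lifting $R$, the action on $M/4$ is $(1+2\xi')\rho$ for some cocycle $\xi'$. Changing the lift changes $\xi'$ by an arbitrary coboundary. By Shapiro's lemma, it suffices to show that the $(r',r)$ entries of $\xi'$ and $\xi$ agree on $G_{K(r,r')}$.

The $r$-th column of $\xi'|_{G_L}$ represents the image of $r\in(M/2)^{G_L}$ under the connecting map of $0\to M/2\to M/4\to M/2\to0$. By Hochschild–Serre, this map is the Bockstein $H^1(U_L,\mathcal F/2)\to H^2(U_L,\mathcal F/2)$, followed by the residues along $R$.

On $U_L$, the class $r$ is the Kummer class of $\phi=(x-r)/(x_0-r)$. Kummer classes lift to $\mu_4$, and $\mathcal L/4$ is the quadratic twist of $\mu_4$ by $-f$. So the Bockstein is $(-f)\cup(\phi)$. Its residues are the tame symbols, namely $(r'-r)/(x_0-r)$ at $r'\ne r$ and $f'(r)(x_0-r)$ at $r$. Modulo squares these are the entries of $\Xi$. ∎

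## 3. The tame part

Let $\sigma\in I$ generate $I/P$ topologically. By [SGA7, IX], the characteristic polynomial of $\sigma$ on $V^P$ is $(x-1)^{2(g-u)}Q(x)$, where $Q$ is a product of cyclotomic polynomials $\Phi_j$ with $j>1$ and $p\nmid j$. As $p$ is odd, Proposition 2.1 gives $V^{\rm w}|_P\cong\rho^{\rm w}|_P$. Hence
$$u=\tfrac12\deg Q+\sum_{R/G}\nu mh.\tag{3}$$

The next lemma is a form of the tame computation in [Bi1].

**Lemma 3.1.** $w(V^P)=(-1)^t\chi_K\big((-1)^{\deg Q/2}Q(1)\big)$.

*Proof.* The monodromy operator contributes the sign of $\det(-\mathrm{Frob})$ on the character group of the torus in the Néron special fibre. This sign is $(-1)^t$; see [Sab]. It remains to treat the semisimplification.

After a positive unramified twist, the semisimplification is symplectic. It is a sum of blocks $W\oplus W^*$ with $W$ irreducible, and of irreducible symplectic blocks $W$. Each $W$ is induced from a tame character $\mu$ of the unramified extension $K_j$ of some degree $j$.

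Identify roots of unity of order prime to $p$ with $\bar k^\times$. The eigenvalues of $\sigma$ on $W$ are then the conjugates of a generator $z$ of $\mathbb F_{q^j}$ over $k$, whose order is that of $\mu$ on units. Moreover
$$(-1)^{\deg Q/2}Q(1)=\prod(z+z^{-1}-2),$$
taken over pairs $\{z,z^{-1}\}$ of eigenvalues different from 1. We compare block by block, using an additive character of level 0. Unramified blocks contribute 1 to both sides.

A block $W\oplus W^*$ has root number $\mu(-1)$. It contributes $\chi_{K_j}((z-1)^2/z)=\chi_{K_j}(z)$ to the right side. Both signs equal $+1$ exactly when $(q^j-1)/\operatorname{ord}(z)$ is even.

If $W$ is irreducible symplectic, then $j=2i$, and $\mu|_{K_i^\times}$ is the unramified quadratic character. Twist $\mu$ by the unramified quadratic character of $K_j$, so that it becomes trivial on $K_i^\times$. The theorem of Fröhlich and Queyrut [FQ] then gives $w(W)=-\mu(x)$, where $x$ is a unit of trace zero over $K_i$.

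The class of $x$ has order 2 in the cyclic group $\mathbb F_{q^j}^\times/\mathbb F_{q^i}^\times$. Thus $\mu(x)=y^{q^i+1}$, where $y^2=z$. The contribution to the right side is
$$\chi_{K_i}\big((y-y^{-1})^2\big)=(y-y^{-1})^{q^i-1}=-y^{q^i+1}=w(W).\qquad∎$$

Put $\Psi_i=(x^i+1)/(x^i-1)=1+2/(x^i-1)$. Congruences of rational functions are taken in $\mathbb Z[x]_{(2)}$.

**Lemma 3.2.** *A quotient of products of cyclotomic polynomials that is $1$ modulo $4$ is a square in $\mathbb Q(x)$.*

*Proof.* Write it as $\prod_{i\text{ odd}}(x^i-1)^{a_i}\prod_{i\ge1}\Psi_i^{b_i}$. Reduction modulo 2 shows that all $a_i=0$. Then $\sum b_i/(x^i-1)=0$ in $\mathbb F_2(x)$. These fractions vanish to distinct orders at infinity, so all $b_i$ are even. ∎

**Proposition 3.3.** $\displaystyle\chi_K(Q(1))=\mathcal H_{\rm t}\prod_{R/G}\chi_L(2^{e-1}m^{s+1})$.

*Proof.* For a root $r$ and $j\in\mathbb Z/m$, put $n_j=\sum_{r'\in\sigma^jY}v_L(\Xi_{r'r})$. This is the $v_{L_0}$-valuation of the product of all the entries in the block $(\sigma^jY,Y)$ of $\Xi$. That product lies in an unramified extension of $L_0$, so $n_j\in\mathbb Z$.

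The integer $n_j$ depends only on $\gcd(j,m)$. To see this, let $\mathcal D$ be the set of discs of a given radius that meet $Y$; it is a single $P$-orbit. The number of pairs in $Y\times\sigma^jY$ lying in a common disc is $d^2/|\mathcal D|$ if $\sigma^j\mathcal D=\mathcal D$, and is $0$ otherwise. This condition depends only on $\gcd(j,m)$. We may therefore write $n_j=\sum_{i\mid\gcd(j,m)}b_i$ with $b_i\in\mathbb Z$.

Let $Z(x)$ be the characteristic polynomial of $\sigma$ on $M^P$. Use the orbit sums as a basis of $M^P/4$, and write $\sigma_0$ for the permutation action of $\sigma$ on them. Then
$$Z(x)\equiv\det(x-\sigma_0)\big(1+2\operatorname{tr}(\xi(\sigma)\sigma_0(x-\sigma_0)^{-1})\big)\pmod 4.$$
On the cycle through $Y$ we have $\sigma_0(x-\sigma_0)^{-1}=\sum_{j=0}^{m-1}x^j\sigma_0^{-j}/(x^m-1)$. By the cocycle relation, the trace of $\xi(\sigma)\sigma_0^{-j}$ on this cycle is the $(\sigma^jY,Y)$ entry of $\xi(\sigma^m)$. This entry is a Kummer character evaluated on a generator of tame inertia of $L_0$, so it equals $n_j$ modulo 2.

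Since $\sum_j n_jx^j/(x^m-1)=\sum_{i\mid m}b_i/(x^i-1)$, we obtain
$$Z(x)\equiv\prod_{R/I}(x^m-1)\prod_{i\mid m}\Psi_i^{b_i}\pmod4.$$
By Lemma 3.2 the two sides differ by a square. For a primitive $m$-th root of unity $z$, put
$$\Theta_r=\prod_{j=1}^{m-1}(1-z^j)^{n_j}=\prod_{i\mid m}(m/i)^{b_i}.$$
Compare leading coefficients at $x=1$, using Proposition 2.1(1) and $\sum b_i=n_0$. Modulo rational squares,
$$2^{n\,v_K(c)}Q(1)\equiv\prod_{R/I}m\,(2m)^{n_0}\,\Theta_r.$$

By (2), $n_0\equiv v_L(f'(r))+s\pmod 2$. Taking the valuation of $\prod_r f'(r)$ gives
$$\sum_{R/I}v_L(f'(r))\equiv n\,v_K(c)+\sum_{R/I}(s+e-1)\pmod2.$$
Each $G$-orbit contains $\nu$ inertia orbits, so
$$\chi_K(Q(1))=\prod_{R/G}\chi_L(2^{e-1}m^{s+1})\,\chi_L\big(m^{v_L(f'(r))}\Theta_r\big).$$

Finally, choose $z\equiv\sigma\pi_r/\pi_r$, and group the pairs $(r,r')\in\Omega_{\rm t}$ by the residue $z^j$ of $\pi_{r'}/\pi_r$. By the projection formula, the $G_L$-orbit of $z^j$ contributes
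$$\chi_{L(z^j)}(1-z^j)^{\,d\,v_L(f'(r))+n_j}$$
to $\mathcal H_{\rm t}$. The product of these contributions is $\chi_L(m^{v_L(f'(r))}\Theta_r)$. ∎

## 4. The wild part

Let $\mathcal O$ be obtained from $\mathbb Z_2$ by adjoining a root of unity of sufficiently large $p$-power order. Fix a primitive $p$-th root of unity $\zeta\in\mathcal O$. Write $\operatorname{tr}\bar z$ for the trace to $\mathbb F_p$ of a residue class. Choose an additive character $\psi$ of $K$ with $\psi(z)=\zeta^{\operatorname{tr}\bar z}$ on $\mathcal O_K$, and put $\psi_E=\psi\circ\operatorname{Tr}_{E/K}$.

### 4.1. Variation of the $\varepsilon$-factor

Let $\omega$ be a character of $G_E$ with Swan conductor $a\ge1$. Define $\gamma(\omega)\in E^\times/(1+\mathfrak m_E)\subset\Gamma$ by
$$\omega(1+y)=\psi_E(y/\gamma(\omega))\qquad(y\in\mathfrak m_E^a).$$
Only the coset $\gamma(\omega)^{-1}(1+\mathfrak m_E)$ contributes to the Gauss integral $\int\omega^{-1}\psi_E$. Hence, for tame $\mu$,
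$$\varepsilon(\omega\mu)=\mu(\gamma(\omega))\,\varepsilon(\omega).\tag{4}$$

Write $G^\alpha$ for the upper ramification groups.

**Lemma 4.1.** *Let $\alpha>0$. Suppose that $G_E\supset G^\alpha$, and that $\omega$ is nontrivial on $G^\alpha$ and trivial on $G^{\alpha+}$. Then $\gamma(\omega)\in\Gamma$ depends only on $\omega|_{G^\alpha}$, and not on $E$.*

*Proof.* For fixed $E$ this is clear, since $G^\alpha=G_E^a$. It therefore suffices to prove invariance under restriction to a finite Galois extension $E'/E$ with $G_{E'}\supset G^\alpha$. By solvability we may assume that $E'/E$ has prime degree.

Then $E'/E$ is unramified or has ramification break less than $a$. Let $a'$ be the Swan conductor of $\omega|_{G_{E'}}$. By [Se1, V, §§2–3], for $y\in\mathfrak m_{E'}^{a'}$ we have $\operatorname{Tr}y\in\mathfrak m_E^a$ and $N(1+y)\equiv1+\operatorname{Tr}y \pmod{\mathfrak m_E^{a+1}}$. Thus $\omega(N(1+y))=\psi_{E'}(y/\gamma(\omega))$. ∎

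Let $\theta$ be a nontrivial irreducible constituent of $\rho|_P$, and let $E_\theta$ be the fixed field of its stabiliser in $G$. Let $\alpha$ be maximal with $\theta|_{G^\alpha}$ nontrivial. Since $G^\alpha/G^{\alpha+}$ is central in $P/G^{\alpha+}$, the group $G^\alpha$ acts on $\theta$ through a character $\lambda_\theta$.

The representation $\theta$ extends to a representation $\tilde\theta$ of $G_{E_\theta}$ with finite image [BH, §1.3]. Apply Brauer induction and take $\lambda_\theta$-isotypic parts. This gives
$$\tilde\theta=\sum_i c_i\operatorname{Ind}_{E_i}^{E_\theta}\omega_i,$$
where $G_{E_i}\supset G^\alpha$ and the characters $\omega_i$ extend $\lambda_\theta$.

By Lemma 4.1, $\gamma_\theta=\gamma(\omega_i)$ depends only on $\lambda_\theta$, and is $G$-equivariant in $\theta$. In particular, $y_\theta=\prod_i N_{E_i/E_\theta}\gamma(\omega_i)^{c_i}$ has class $(\dim\theta)\gamma_\theta$ in $\Gamma$.

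**Lemma 4.2.** *Let $W$ be a virtual Weil representation of $E_\theta$, of dimension zero, whose constituents are $\theta$-isotypic on $P$. Then $\varepsilon(W)^{\dim\theta}=\det W(y_\theta)$.*

*Proof.* By Clifford theory, $W=\tilde\theta\otimes T$ with $T$ tame of dimension zero. Over $E_i$, the representation $T$ is an integral combination of representations $\operatorname{Ind}(\mu-1)$, induced from tame characters of unramified extensions. Inductivity in dimension zero, (4) and Lemma 4.1 give
$$\varepsilon(\omega_i\otimes T)=\det T\big(N_{E_i/E_\theta}\gamma(\omega_i)\big).$$
So $\varepsilon(W)=\det T(y_\theta)$. Finally, $\det W=(\det T)^{\dim\theta}$. ∎

For $Z\in(\Gamma\otimes\operatorname{End}\mathcal O[R])^G$, define
$$\{Z\}=\operatorname{inv}_K\operatorname{tr}(\partial Z\cup\partial\Xi)\in\mathcal O/2.$$
Suppose that $Z=\sum_{x\in X}z_x\otimes F_x$, with $X$ a finite $G$-set and $z_x$, $F_x$ equivariant in $x$. The projection formula gives
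$$\{Z\}=\sum_{x\in X/G}\big\langle z_x,\operatorname{tr}(F_x\Xi)\big\rangle_{K(x)},\tag{5}$$
where $\langle z,z'\rangle=\operatorname{inv}(\partial z\cup\partial z')$ is the additive Hilbert symbol, extended $\mathcal O$-linearly.

Let $\Pi_\theta$ be the $\theta$-isotypic projector, and put $\mathcal G=\sum_{\theta\neq1}\gamma_\theta\otimes\Pi_\theta$. By Proposition 2.1 and Clifford theory, $V^{\rm w}-\rho^{\rm w}$ is the sum, over $G$-orbits of $\theta$, of the virtual representations induced from
$$W_\theta=\Pi_\theta(M\otimes\bar{\mathbb Q}_2)-\Pi_\theta\rho.$$
The same proposition gives $\det W_\theta\equiv1+2\operatorname{tr}(\Pi_\theta\xi)\pmod{4\mathcal O}$. Each $\dim\theta$ is a power of $p$. So Lemma 4.2 and (5) show that, for some odd $N$,
$$\varepsilon(V^{\rm w}-\rho^{\rm w})^N\equiv1+2\{\mathcal G\}\pmod{4\mathcal O}.\tag{6}$$

### 4.2. The matrix $\mathcal G$

For $r,r'$ in one $P$-orbit $Y$, put $a(r,r')=\pi_{r'}/\pi_r-1$. Let $\Pi_Y$ be the projector onto the sum-zero part of $\mathcal O[Y]$, and let $m_Y$ be the value of $m$ on $Y$.

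**Proposition 4.3.**
$$\mathcal G=\sum_{(r,r')\in\Omega_{\rm w}}[a(r,r')]\otimes(\mathbf e_{rr}-\mathbf e_{rr'})+\sum_{Y\in R/P}\Big([m_Y]\otimes\Pi_Y+\sum_{j\in\mathbb F_p^\times}[j]\otimes\zeta^j\Pi_Y\Big).$$

*Proof.* We compare the two sides on a basis of each $\mathcal O[Y]$.

**Step 1: the basis.** The valuations of the $a(r,r')$ define a $P$-invariant ultrametric on $Y$. Its balls are the orbits of the groups $G^\alpha$, $\alpha>0$. This is Herbrand's theorem for extensions that need not be Galois [De3, Appendice].

Let $B$ be a ball with $|B|>1$. For $r,r'\in B$, let $\bar a(r,r')$ be the class of $a(r,r')$ modulo elements whose valuation exceeds the minimum attained on $B$. These classes are fixed by $P$, and satisfy
$$\bar a(r,r'')=\bar a(r,r')+\bar a(r',r'').$$
So $\tau\mapsto\bar a(r,\tau r)$ is a homomorphism, independent of $r\in B$, from $\mathrm{Stab}_P(B)$ onto an elementary abelian $p$-group $T_B$.

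For a nontrivial character $\varphi$ of $T_B$, fix $r\in B$ and put
$$\mathbf b=\sum_{r'\in B}\varphi(\bar a(r,r'))^{-1}\,r'.$$
Changing $r$ only rescales $\mathbf b$. The stabiliser of $B$ acts on $\mathbf b$ through the character $\omega(\tau)=\varphi(\bar a(r,\tau r))$.

These vectors, together with the constant vector, are $|Y|$ in number. They are pairwise orthogonal, and their Hermitian norms are powers of $p$. They therefore form a basis of $\mathcal O[Y]$. Both sides of the proposition kill the constant vector.

Take $\alpha$ maximal with $G^\alpha r=B$. Then $\omega$ is nontrivial on $G^\alpha$ and trivial on $G^{\alpha+}$. If $\Pi_\theta\mathbf b\ne0$, then $\lambda_\theta=\omega|_{G^\alpha}$.

Let $K_1$ be the maximal tame subextension of $K(R)/K$, and let $E=K_1(B)$ be the field of definition of $B$ over $K_1$. We may regard $\omega$ as a character of $G_E$. Lemma 4.1 gives $\mathcal G\mathbf b=\gamma(\omega)\otimes\mathbf b$.

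**Step 2: computing $\gamma(\omega)$.** Put $B_j=\{r'\in B:\varphi(\bar a(r,r'))=\zeta^j\}$. We claim that
$$\gamma(\omega)=[m_Y]+\sum_{r'\in Y\setminus B}[a(r,r')]+p\sum_{r'\in B_1}[a(r,r')].\tag{7}$$

Let $e_1=e(K_1/K)$. Choose conjugate uniformisers $\varpi_{r'}$ of the totally ramified extensions $K_1(r')/K_1$, for $r'\in Y$, and put $a_1(r,r')=\varpi_{r'}/\varpi_r-1$. In $K_1(r)$ the element $\pi_r$ has valuation $e_1/m_Y$, which is prime to $p$. Writing it as a unit times a power of $\varpi_r$ gives
$$[a(r,r')]=[e_1/m_Y]+[a_1(r,r')].\tag{8}$$

Let $Z$ be $B$ or $B_0$. Then $\varpi_Z=\prod_{r'\in Z}\varpi_{r'}$ is a uniformiser of $K_1(Z)$. For a conjugate $Z'\neq Z$ over $K_1$,
$$[\varpi_{Z'}/\varpi_Z-1]=\sum_{r'\in Z'}[a_1(r,r')].\tag{9}$$
Indeed, $F_Z(x)=\prod_{r'\in Z}(x-\varpi_{r'})$ has coefficients in $\mathcal O_{K_1}[\varpi_Z]$. So all the coefficients of $F_{Z'}-F_Z$ are divisible by $\varpi_{Z'}-\varpi_Z$. The constant term therefore dominates in $F_{Z'}(\varpi_r)=(F_{Z'}-F_Z)(\varpi_r)$, which gives (9).

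The character $\omega$ cuts out the cyclic extension $K_1(B_0)/E$ of degree $p$. Put $y_0=\varpi_{B_1}/\varpi_{B_0}-1$, and let $\tau$ be the generator with $\omega(\tau)=\zeta$. By the explicit reciprocity law [Se1, XV, §3], the arithmetically normalised symbol of $1+y$, for $v_E(y)\ge v_E(Ny_0)$, is $\tau^{-\operatorname{tr}\overline{y/Ny_0}}$. In our normalisation, therefore,
$$\omega(1+y)=\zeta^{\operatorname{tr}\overline{y/Ny_0}}.$$

Put $\delta_E=\prod_{B'\ne B}(1-\varpi_{B'}/\varpi_B)$, the product over the other conjugates of $B$ over $K_1$. Euler's trace formula gives $\operatorname{Tr}_{E/K_1}(z/\delta_E)\equiv z\pmod{\mathfrak m}$ for $z\in\mathcal O_E$. Hence $\psi_E(z/(e_1\delta_E))=\zeta^{\operatorname{tr}\bar z}$, and
$$\gamma(\omega)=[e_1]+[\delta_E]+p[y_0].$$
The number of $B'\ne B$ is even, so the signs in $\delta_E$ cancel. Substitute (9), and then (8). There are $|Y|$ terms $[a_1]$, counted with multiplicity, and $|Y|\,[j]=[j]$ for $j\in\mathbb F_p^\times$. This proves (7).

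**Step 3: the right side.** Let $S$ be the first sum in the proposition. Viewing vectors as functions on $Y$,
$$(S\mathbf b)(r)=\sum_{r'\ne r}[a(r,r')]\otimes(\mathbf b(r)-\mathbf b(r')).$$
This vanishes for $r\notin B$, because $[a(r,r')]$ is then constant on $B$.

For $r\in B$ and $j\neq0$, put $\Sigma_j=\sum_{r'\in B_j}[a(r,r')]$. Multiplication by $j$ on $T_B$ shows that $\Sigma_j=\Sigma_1+(|B|/p)[j]=\Sigma_1+[j]$. We also have
$$\sum_{j\neq0}(1-\zeta^{-j})=p,\qquad\sum_{j\neq0}[j]\otimes(1-\zeta^{-j})=-\sum_{j\neq0}[j]\otimes\zeta^j,$$
the second by Wilson's theorem. Thus (7) gives
$$S\mathbf b=\Big(\gamma(\omega)\otimes1-[m_Y]\otimes1-\sum_{j\neq0}[j]\otimes\zeta^j\Big)\mathbf b.$$
Since $\Pi_Y\mathbf b=\mathbf b$, the proposition follows. ∎

Let $\mathfrak g_L=\sum_{x\in k_L^\times}\chi_L(x)\zeta^{\operatorname{tr}x}$ and $q_L=|k_L|$. Then
$$q_L\equiv\chi_L(-1),\qquad\mathfrak g_L^2=\chi_L(-1)q_L\equiv1\pmod4.\tag{10}$$
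We evaluate $1+2\{\mathcal G\}$ modulo 4 by applying (5) to the three terms of Proposition 4.3.

* The first term gives $\prod_{\Omega_{\rm w}/G}(a(r,r'),f'(r)(r'-r))_{K(r,r')}$. By (2), this equals $\mathcal H_{\rm w}\prod_{R/G}\chi_L(-1)^s$.
* The element $\operatorname{tr}(\Pi_Y\Xi)$ has the same Kummer class as $D_Y$, since the diagonal entries cancel modulo 2. By (2), the second term gives $\prod_{R/G}\chi_L(m)^s$.
* For the same reason, the third term gives $1$ if $[k:\mathbb F_p]\,\mathrm{sw}$ is even. Otherwise it gives $1+2\sum_{(j/p)=-1}\zeta^j=-\sum_j(j/p)\zeta^j$. By Hasse–Davenport and (10), in both cases this is congruent to $\prod_{R/G}(-\mathfrak g_L)^s$.

So (6) becomes
$$\varepsilon(V^{\rm w}-\rho^{\rm w})^N\equiv\mathcal H_{\rm w}\prod_{R/G}\big(-\chi_L(-m)\mathfrak g_L\big)^s\pmod{4\mathcal O}.\tag{11}$$

### 4.3. The permutation representation

**Lemma 4.4.** *We have $w(\rho^{\rm w},\psi)=\prod_{R/G}w_r$, where*
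$$w_r=\chi_L(-1)^{mh}\cdot\begin{cases}\chi_L(m\,\delta_r\pi_r^{-s})&s\text{ even},\\ \chi_L(2m)\,\mathfrak g_L/\sqrt{q_L}&s\text{ odd}.\end{cases}$$

*Proof.* The orbit of $r$ contributes $\operatorname{Ind}_{L_0}^K\rho_1$, where $\rho_1=\operatorname{Ind}_L^{L_0}1-1$ has dimension $2h$. The square of the Langlands constant of $L_0/K$ is $(\det\operatorname{Ind}_{L_0}^K1)(-1)=\chi_L(-1)^{m-1}$. So
$$w_r=\chi_L(-1)^{(m-1)h}\,w(\rho_1).$$
By Deligne's theorem [De2], $w(\rho_1)=w(\det\rho_1)\,w_2(\rho_1)$, where $w_2$ is the second Stiefel–Whitney class, viewed as a sign. By Serre's theorem [Se2], $w_2(\rho_1)$ is the Hasse invariant of the trace form of $L/L_0$, multiplied by $(2,\operatorname{disc}(L/L_0))_{L_0}$.

Let $F$ be the minimal polynomial of $\pi_r$ over $L_0$. Since $d$ and $p$ are odd, $L_0^\times/L_0^{\times2}\to L^\times/L^{\times2}$ is bijective. Choose $\beta\in L_0^\times$ in the square class of $F'(\pi_r)$. By (1) this is the square class of $m\delta_r$, so $v_{L_0}(\beta)\equiv s\pmod 2$.

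The trace form is isometric to $\beta\operatorname{Tr}(x^2/F'(\pi_r))$. By Euler's formula, this is the sum of $\langle\beta\rangle$ and $h$ hyperbolic planes. Hence
$$w_2(\rho_1)=\chi_L((-1)^h2)^s,\qquad\det\rho_1=((-1)^h\beta,\,\cdot\,)_{L_0}.$$

On $\mathcal O_{L_0}$ we have $\psi_{L_0}(z)=\zeta^{m\operatorname{tr}\bar z}$. For even $s$, the character $\det\rho_1$ is unramified and has root number $\chi_L((-1)^hm\delta_r\pi_r^{-s})$. For odd $s$, it is tamely ramified and has root number $\chi_L(m)\mathfrak g_L/\sqrt{q_L}$. Multiplying the factors proves the lemma. ∎

### 4.4. Proof of Theorem A

The representations $V^{\rm w}(\frac12)$ and $\rho^{\rm w}$ are self-dual. They have the same dimension and Swan conductor, and no inertia invariants. So their $\varepsilon$-factors have the same absolute value. As $\psi$ has level $-1$, the formula for unramified twists gives
$$\varepsilon(V^{\rm w}-\rho^{\rm w})=q^{\mathrm{sw}/2}\,\frac{w(V^{\rm w})}{w(\rho^{\rm w})}=w(V^{\rm w})\prod_{R/G}\frac{q_L^{s/2}}{w_r}.$$

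Put $\kappa_r'=\kappa_r\,\chi_L(2^{e-1}m^{s+1})$. Explicitly, $\kappa'_r=\chi_L((-1)^{s/2}m\delta_r\pi_r^{-s})$ for even $s$, and $\kappa'_r=-\chi_L((-1)^{(s-1)/2}2)$ for odd $s$. By Lemma 4.4 and (10), each $q_L^{s/2}/w_r$ lies in $\mathcal O$, and
$$q_L^{s/2}/w_r\equiv\chi_L(-1)^{mh}\,\kappa'_r\,\big(-\chi_L(-m)\mathfrak g_L\big)^s\pmod{4\mathcal O}.$$
These elements have square 1 modulo 4, so the odd exponent $N$ can be dropped from (11). Since $1\not\equiv-1\pmod{4\mathcal O}$, we obtain an equality of signs:
$$w(V^{\rm w})=\mathcal H_{\rm w}\prod_{R/G}\chi_L(-1)^{mh}\kappa'_r.$$
Multiply by the value of $w(V^P)$ given by Lemma 3.1 and Proposition 3.3. By (3), the factors $\chi_K(-1)^{\deg Q/2}$ and $\chi_L(-1)^{mh}$ combine to $\chi_K(-1)^u$. This proves Theorem A. ∎

## 5. Proof of Theorem B

The unramified case is [Mo, Thm. 1.8]. So let $K'=K(\sqrt\pi)$ for a uniformiser $\pi$. Let $J',t',u'$ belong to $C':y^2=\pi f(x)$. Put
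$$\mathcal E=\operatorname{def}(C)+\operatorname{def}(C')+\dim J(K)/N_{K'/K}J(K').$$
Write $\operatorname{Tam}$ for the Tamagawa number. By [Mo, Lemma 3.4],
$$\dim J(K)/N_{K'/K}J(K')=\operatorname{ord}_2\frac{\operatorname{Tam}(J/K)\operatorname{Tam}(J'/K)}{\operatorname{Tam}(J/K')}.\tag{12}$$

Also $\operatorname{def}(C_{K'})=0$. Indeed, $C$ has a $K$-rational divisor class of degree $g-1$ by Lichtenbaum's theorem (see [PS]). Its Brauer obstruction is killed by 2, and so vanishes over $K'$.

### 5.1. Tamagawa numbers modulo squares

For a weighted graph, let $\mathcal T$ be the sum over spanning trees of the product of the edge weights. The use of [BL] in the next lemma follows [Mo].

**Lemma 5.1.** *Let a curve $X/K$ have a regular model with strict normal crossings. Let the components $v$ of the special fibre have multiplicities $m_v$ and constant fields of degree $r_v$ over $k$. In the dual graph over $k$, give a crossing $y\in v\cap v'$ the weight $[k(y):k]m_vm_{v'}$. Then*
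$$2^{\operatorname{def}(X)}\operatorname{Tam}(\operatorname{Jac}X)\equiv\mathcal T\prod_vr_v\pmod{\mathbb Q^{\times2}}.$$

*Proof.* Let $d_0=\gcd(m_v)$ and $d_1=\gcd(r_vm_v)$. The latter is the index of $X$ [PS]. By [BL, Thm. 1.17], the left side equals $d_1/d_0$ times the order of the torsion in the cokernel of the matrix $\big(r_v^{-1}(v\cdot v')_k\big)$.

The primitive right and left null vectors of this matrix are $(m_v/d_0)$ and $(r_vm_v/d_1)$. The order of the torsion is therefore the absolute value of the $v$-th principal cofactor, divided by $r_vm_v^2/(d_0d_1)$.

The matrix $\big(-m_vm_{v'}(v\cdot v')_k\big)$ is the weighted Laplacian. By the matrix-tree theorem, the left side of the lemma is $d_1^2\,\mathcal T/\prod_v r_vm_v^2$. ∎

We also use two standard facts about such a model (see [BLR, Ch. 9]). The split toric rank of the Jacobian is the first Betti number of the dual graph over $k$. The genus minus the unipotent rank is the arithmetic genus of the reduced special fibre.

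### 5.2. A common model

Let $\mathcal B$ be the branch locus: $R$, together with $\infty$ if $n$ is odd. Blow up closed points of $\mathbb P^1_{\mathcal O_K}$ to obtain a model $\mathcal Y$ on which the special fibre and the closure of $\mathcal B$ form a strict normal crossings divisor. Call a crossing *horizontal* if it lies on the closure of $\mathcal B$, and *vertical* otherwise.

Give each component the colour $0,1,2$ or $3$ according as the orders of $(f,\pi)$ along it are $(0,0),(1,0),(0,1)$ or $(1,1)$ modulo 2. Horizontal components have colour 1. We use three counts:

* $n_{ij}$ is the number of geometric vertical crossings with colours $i$ and $j$;
* $\ell_i$ is the number of geometric horizontal crossings on vertical components of colour $i$;
* $N_\pi$ is the number of $r\in\mathcal B/G$ such that $\pi$ is not a square in $K(r)$.

The closure of $r$ meets a component of multiplicity $e$. So $\ell_2+\ell_3$ is the sum of $\nu$ over the $r\in\mathcal B/G$ with $e$ odd. It is even, because $\sum_{\mathcal B/G} e\nu=2g+2$.

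Let $A\cong(\mathbb Z/2)^2$ be the Galois group of $K(x,\sqrt f,\sqrt\pi)/K(x)$. Call a vertical component or a crossing *full* if its decomposition group is $A$.

For $H\subset A$, let $\mathcal X_H$ be the normalisation of $\mathcal Y$ in the fixed field of $H$. The four proper subgroups give models of $C_{K'}$, $C$, $C'$ and $\mathbb P^1_{K'}$. We measure all multiplicities using $\pi$. For curves over $K'$, this changes $\mathcal T$ only by a power of 4.

At a crossing with local equations $x_1,x_2$, each sheet of $\mathcal X_H$ is obtained étale locally by adjoining square roots of monomials in $x_1,x_2$. It is regular with normal crossings, unless it has the form $z^2=x_1x_2$. In that case one blow-up resolves it. Let $S_H$ be the number of singular closed points of $\mathcal X_H$.

Let $\Upsilon_H$ be the graph whose vertices are the vertical components of $\mathcal X_H$, and whose edges are the points over vertical crossings. Write $\deg$ for local degrees over $\mathcal Y$. Give an edge over a crossing $y$, whose branches have multiplicities $m_1,m_2$, the weight $\deg\cdot[k(y):k]\,m_1m_2$.

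For the generic fibre of $\mathcal X_H$, Lemma 5.1 gives
$$2^{\operatorname{def}}\operatorname{Tam}\equiv2^{S_H}\,\mathcal T(\Upsilon_H)\prod_{v\in\Upsilon_H}r_v\pmod{\mathbb Q^{\times2}}.\tag{13}$$
To see this, note first that at regular points the weights are those of Lemma 5.1. Now take a singular point of degree $j$ over $k$.

* Over a vertical crossing, the blow-up inserts a vertex with $r_v=j$, and two edges of weights $2jm_1(m_1+m_2)$ and $2jm_2(m_1+m_2)$. Replacing these by one edge of weight $2jm_1m_2$ divides $\mathcal T$ by $2j(m_1+m_2)^2$.
* Over a horizontal crossing, it adds a leaf with $r_v=j$, joined by an edge of weight $2jm_1^2$.

In both cases the point contributes a factor 2 modulo squares, which proves (13).

**Proposition 5.2.** $(-1)^{\mathcal E}=(-1)^{t+t'+N_\pi}\chi_K(-1)^{n_{03}}$.

*Proof.* We multiply (13) over the four proper subgroups $H$. For any $\mathbb Q[A]$-module $\Lambda$ there is a functorial isomorphism
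$$\Lambda\oplus(\Lambda^A)^{\oplus2}\cong\bigoplus_{|H|=2}\Lambda^H.\tag{14}$$

*Constant fields.* Apply (14) to the permutation module on the geometric components of $\mathcal X_1$. A permutation representation of Frobenius determines its orbit lengths. So the product of all the $r_v$ is a square.

*Trees.* On functions on the vertices of $\Upsilon_H$, consider the weighted Laplacian divided at each vertex $v$ by $\deg v$. Pullback identifies this operator with the restriction to $H$-invariants of the corresponding operator for $\Upsilon_1$. By the matrix-tree theorem, the product of its nonzero eigenvalues is
$$\mathcal T(\Upsilon_H)\,\frac{\sum_v\deg v}{\prod_v\deg v}.$$
By (14), the product of these four numbers is a square.

The sum $\sum\deg v$ is $[A:H]$ times the number of vertices of $\Upsilon_A$. So the four sums contribute 2 modulo squares. The local degrees over one vertex of $\Upsilon_A$ multiply to $1$, $16$ or $32$, according as its decomposition group has order $1$, $2$ or $4$. Hence $\prod_H\mathcal T(\Upsilon_H)\equiv2^{1+\mathcal V}$, where $\mathcal V$ is the number of full components.

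*Singular points.* If one of the colours at a crossing is 0, there are no singular points above it. If the colours are equal and nonzero, two of the quadratic covers have one each, and $\mathcal X_1$ has an odd number exactly when the crossing is full. If the colours are distinct and nonzero, there is exactly one in total, and the crossing is full.

Together with (12), these three computations give
$$\mathcal E\equiv1+\mathcal V+\#\{\text{full crossings with both colours nonzero}\}\pmod2.$$
The split toric rank of $J/K'$ is $t+t'$, so
$$t+t'=b_1(\Upsilon_1)\equiv1+\mathcal V+\#\{\text{full vertical crossings}\}\pmod2.$$
Adding the two congruences,
$$\mathcal E+t+t'\equiv\#\{\text{full horizontal crossings}\}+\#\{\text{full crossings involving colour }0\}.$$
The horizontal crossing of $r$ is full exactly when $\pi\notin K(r)^{\times2}$. So the first count is $N_\pi$.

For the second count, let $v$ be a component of colour 0. Dividing $f$ and $\pi$ by even powers of a uniformiser at $v$ gives classes $\bar f,\bar\pi\in k(v)^\times/k(v)^{\times2}$. Their Hilbert symbol at a point $y\in v$ is trivial unless $y$ is a crossing with a component of nonzero colour. Crossings between two components of colour 0 are never full.

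A crossing $y$ with a component of nonzero colour is full exactly when $\bar f,\bar\pi$ are independent modulo squares in the completion $k(v)_y$. If the other colour is 1 or 2, the symbol is $-1$ exactly in that case. If the other colour is 3, the same holds after multiplying the symbol by $\chi_K(-1)^{[k(y):k]}$.

Hilbert reciprocity in each field $k(v)$ now shows that $-1$ raised to the second count is $\chi_K(-1)^{n_{03}}$. ∎

**Lemma 5.3.** $u+u'\equiv1+\frac12(\ell_2+\ell_3)+n_{03}\pmod2$.

*Proof.* Work over $\bar k$. For $F\in\{f,\pi f,\pi\}$, let $V_F$ count the vertical components on which $F$ has even order, and let $E_F$ count the crossings between two of them. Let $b_F$ count their crossings with components, vertical or horizontal, on which $F$ has odd order.

By Riemann–Hurwitz on each component, the reduced special fibre of the cover $\sqrt F$ has arithmetic genus $b_F/2-V_F+E_F$. For the three choices of $F$, these numbers are $g-u$, $g-u'$ and $0$. We have
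$$\begin{aligned}b_f&=n_{01}+n_{03}+n_{12}+n_{23}+\ell_0+\ell_2,\\ b_{\pi f}&=n_{01}+n_{02}+n_{13}+n_{23}+\ell_0+\ell_3,\\ b_\pi&=n_{02}+n_{03}+n_{12}+n_{13}.\end{aligned}$$
The geometric dual graph of $\mathcal Y$ is a tree, so $\sum_F(V_F+E_F)\equiv1+n_{12}+n_{13}+n_{23}$. Add the first two genera and subtract the third:
$$u+u'\equiv1+\tfrac12(\ell_2+\ell_3)+n_{01}+\ell_0+n_{12}+n_{13}\pmod 2.$$

A double cover of $\mathbb P^1$ has an even number of branch points. Applied to $\sqrt\pi$ on the components of colour 1, this shows that $n_{12}+n_{13}$ is even. Applied to $\sqrt f$ on the components of colour 0, it shows that $n_{01}+\ell_0+n_{03}$ is even. The lemma follows. ∎

### 5.3. Conclusion

Inductivity of root numbers gives $w(J/K')=\chi_K(-1)^g\,w(J/K)\,w(J'/K)$. Apply Theorem A to $f$ and to $\pi f$, with the same uniformisers. The factors $\kappa_r$ cancel, and the projection formula gives
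$$w(J/K')=(-1)^{t+t'}\chi_K(-1)^{g+u+u'}\prod_{R/G}(\pi,\delta_r)_L.\tag{15}$$

Modulo squares, $\Delta=\prod_{R/G}\operatorname{disc}(L/K)$. Let $L_{\rm ur}$ be the maximal unramified subextension of $L/K$. Then $\operatorname{disc}(L/L_{\rm ur})=(-1)^{\lfloor e/2\rfloor}N_{L/L_{\rm ur}}(\pi_r^{e-1}\delta_r)$, and $(\pi,\operatorname{disc}(L_{\rm ur}/K))_K=(-1)^{\nu-1}$. The tower formula for discriminants gives
$$(\pi,\operatorname{disc}(L/K))_K\,(\pi,\delta_r)_L=(-1)^{e(\nu-1)}\chi_L(-1)^{\lfloor e/2\rfloor}(\pi,\pi_r)_L^{e-1}=\iota_r\,(-1)^{e\nu}\chi_L(-1)^{\lfloor e/2\rfloor},$$
where $\iota_r=1$ if $\pi\in L^{\times2}$ and $\iota_r=-1$ otherwise.

The last expression equals 1 for $r=\infty$, so we may multiply over $\mathcal B/G$. Using $\sum e\nu=2g+2$, we obtain
$$(\pi,\Delta)_K\prod_{R/G}(\pi,\delta_r)_L=(-1)^{N_\pi}\chi_K(-1)^{g+1-(\ell_2+\ell_3)/2}.$$
Combining this with (15), Lemma 5.3 and Proposition 5.2 gives
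$$w(J/K')\,(\pi,\Delta)_K=(-1)^{t+t'+N_\pi}\chi_K(-1)^{n_{03}}=(-1)^{\mathcal E}.$$
This proves Theorem B. ∎

**Proof of Corollary C.** By [Mo, Thm. 1.6] and Hilbert reciprocity, it suffices to know the formula of Theorem B at every place that does not split in $F'$. At odd places this is Theorem B. At real places, and at places above 2 satisfying condition 2 or 3, it is [Mo, Thm. 1.8]. ∎

## References

* [B+] A. Best et al., *A user's guide to the local arithmetic of hyperelliptic curves*, arXiv:2007.01749.
* [Bi1] M. Bisatt, *Explicit root numbers of abelian varieties*, arXiv:1711.09961.
* [Bi2] M. Bisatt, *Root number of the Jacobian of $y^2=x^p+a$*, arXiv:2102.05720.
* [BL] S. Bosch, Q. Liu, *Rational points of the group of components of a Néron model*, Manuscripta Math. 98 (1999).
* [BLR] S. Bosch, W. Lütkebohmert, M. Raynaud, *Néron Models*, Springer, 1990.
* [BH] C. Bushnell, G. Henniart, *To an effective local Langlands correspondence*, Mem. Amer. Math. Soc. 231 (2014).
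* [De1] P. Deligne, *Les constantes des équations fonctionnelles des fonctions L*, Lecture Notes in Math. 349 (1973).
* [De2] P. Deligne, *Les constantes locales de l'équation fonctionnelle de la fonction L d'Artin d'une représentation orthogonale*, Invent. Math. 35 (1976).
* [De3] P. Deligne, *Les corps locaux de caractéristique p, limites de corps locaux de caractéristique 0*, in *Représentations des groupes réductifs sur un corps local*, Hermann, 1984.
* [DH] P. Deligne, G. Henniart, *Sur la variation, par torsion, des constantes locales d'équations fonctionnelles de fonctions L*, Invent. Math. 64 (1981).
* [DDMM] T. Dokchitser, V. Dokchitser, C. Maistret, A. Morgan, *Arithmetic of hyperelliptic curves over local fields*, arXiv:1808.02936.
* [FQ] A. Fröhlich, J. Queyrut, *On the functional equation of the Artin L-function for characters of real representations*, Invent. Math. 20 (1973).
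* [Ka] K. Kato, *Swan conductors with differential values*, Adv. Stud. Pure Math. 12 (1987).
* [Ko] S. Kobayashi, *The local root number of elliptic curves with wild ramification*, Math. Ann. 323 (2002).
* [Me] L. Melninkas, *Root numbers of 5-adic curves of genus two having maximal ramification*, arXiv:2102.07745.
* [Mo] A. Morgan, *2-Selmer parity for hyperelliptic curves in quadratic extensions*, arXiv:1504.01960.
* [PS] B. Poonen, M. Stoll, *The Cassels–Tate pairing on polarized abelian varieties*, Ann. of Math. 150 (1999).
* [Ro] D. Rohrlich, *Galois theory, elliptic curves, and root numbers*, Compositio Math. 100 (1996).
* [Sab] M. Sabitova, *Root numbers of abelian varieties*, Trans. Amer. Math. Soc. 359 (2007).
* [Sai] T. Saito, *Local constant of $\mathrm{Ind}_K^L1$*, Comment. Math. Helv. 70 (1995).
* [Sch] E. Schaefer, *2-descent on the Jacobians of hyperelliptic curves*, J. Number Theory 51 (1995).
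* [Se1] J.-P. Serre, *Local Fields*, Springer, 1979.
* [Se2] J.-P. Serre, *L'invariant de Witt de la forme $\mathrm{Tr}(x^2)$*, Comment. Math. Helv. 59 (1984).
* [SGA7] A. Grothendieck, *Groupes de monodromie en géométrie algébrique I*, Lecture Notes in Math. 288 (1972).
* [St] M. Stoll, *On the arithmetic of the curves $y^2=x^\ell+A$, II*, J. Number Theory 93 (2002).
* [Ta] J. Tate, *Number theoretic background*, Proc. Sympos. Pure Math. 33, part 2 (1979).
* [Ya] S. Yasuda, *Local constants in torsion rings*, J. Math. Sci. Univ. Tokyo 16 (2009).
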